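\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{remark*}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\Dec}{\operatorname{Dec}}
\let\le\leqslant
\let\ge\geqslant

\begin{document}

\title{Asymptotically Good Classical Computation\\ under Adversarial Faults}
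\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study computation on encoded data when an adversary corrupts a constant fraction of all wires after every time step. We show that every Boolean circuit of width $w$ can be simulated in this model at a constant rate, which can be arbitrarily close to $1$, and with a slowdown polylogarithmic in $w$. Moreover, with a large constant alphabet and constant fan-in, any fraction $\eps<1/2$ of faults can be tolerated at any rate below $1-2\eps$, which is optimal. The main tool is the lifted product over a non-abelian group, used as a way to switch between two good LDPC codes.
\end{abstract}

\section*{Introduction}

The theory of reliable computation with unreliable components goes back to von Neumann~\cite{vN}. When gates fail independently at random, it is enough to replace each wire by a bundle of logarithmically many copies~\cite{vN,Pip}. This does not work against an adversary, who simply destroys one bundle. To survive a constant fraction of adversarial faults, the whole state of the computer must have linear distance at every moment. For storage this can be arranged with expander codes~\cite{SS,CV}, following the approach of Taylor~\cite{Tay}. The difficulty, already studied by Elias~\cite{Eli}, is to compute on data stored in a code of positive rate.

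We use the fault model of G\'al and Szegedy~\cite{GS}, with encoded inputs and outputs as in Spielman~\cite{Spi}. A \emph{layer} of width $N$ and fan-in $\Delta$ over an alphabet $\Sigma$ is a map $\Sigma^N\to\Sigma^N$ in which every output symbol depends on at most $\Delta$ input symbols. A layer is \emph{Boolean} if $\Sigma=\{0,1\}$ and $\Delta=2$. A \emph{circuit} is a sequence of layers $F_1,\dots,F_T$. An \emph{$\eps$-faulty run} of this circuit on a word $y$ is any sequence $y_0,\dots,y_T$ such that
\[
d(y_0,y)\le\eps N,\qquad d\bigl(y_j,F_j(y_{j-1})\bigr)\le\eps N\quad(1\le j\le T),
\]
where $d(\cdot,\cdot)$ is the Hamming distance. Thus the faults may depend on everything, they may hit idle wires, and there is no noiseless side computation.

A \emph{scheme} for width $w$ consists of an encoder $\Enc\colon\{0,1\}^w\to\Sigma^N$, a decoder $\Dec\colon\Sigma^N\to\{0,1\}^w$, and a rule that assigns to every Boolean layer $f$ of width $w$ a circuit $\hat f$ of width $N$ with at most $\tau$ layers. We call $w/(N\log_2|\Sigma|)$ the \emph{rate} and $\tau$ the \emph{slowdown}. The scheme is \emph{$\eps$-tolerant} if for all $T\ge0$, all $f_1,\dots,f_T$, and all $x$, every $\eps$-faulty run of the concatenation of $\hat f_1,\dots,\hat f_T$ on $\Enc(x)$ ends in a word that is decoded to $f_T\circ\dots\circ f_1(x)$. Note that the encoder and the decoder do not depend on the simulated circuit, and that its depth $T$ is unlimited. A family of schemes is \emph{explicit} if $\Enc$, $\Dec$, and $f\mapsto\hat f$ are computable in polynomial time.

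The problem we address is whether there are efficient schemes with \emph{constant} $\eps$. G\'al and Szegedy~\cite{GS} obtained small circuits that tolerate a constant fraction of faults in each layer for approximate versions of symmetric functions, and related the general question to probabilistically checkable proofs (PCPs). Spielman's scheme~\cite{Spi} handles general computations, but it is designed for random faults. The problem received new attention when Anshu, Breuckmann, and Nguyen~\cite{ABN} proposed adversarial fault tolerance as an approach to quantum PCPs. The closest earlier work is the recent scheme of Anshu, Breuckmann, Golowich, Nguyen, and Vazirani~\cite{ABGNV}, which leads to PCPs of almost linear size with an inverse polylogarithmic soundness gap. To the best of our knowledge, in all earlier general schemes of polynomial width the tolerated fraction of adversarial faults tends to zero as $w\to\infty$.

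We show that the fraction of faults and the rate can be constant simultaneously.

\begin{theorem}\label{th:binary}
For every $r\in(0,1)$ there exist $\eps>0$ and an explicit family of $\eps$-tolerant schemes with Boolean layers, one for each sufficiently large $w$, of rate at least $r$ and slowdown $O(\log^{10}w)$.
\end{theorem}

Taking $T=0$ in the definition, we see that the encoder of an $\eps$-tolerant scheme has distance greater than $2\lfloor\eps N\rfloor$. By the Singleton bound its rate is at most $1-2\eps+o(1)$. Our second result says that over large alphabets this is the only restriction. Computing for an unlimited time then needs no more redundancy than transmitting the data once.

\begin{theorem}\label{th:singleton}
For every $\eps\in(0,1/2)$ and $r\in(0,1-2\eps)$ there exist an alphabet $\Sigma$, a constant $\Delta$, and an explicit family of $\eps$-tolerant schemes over $\Sigma$ with fan-in $\Delta$, one for each sufficiently large $w$, of rate at least $r$ and slowdown $O(\log^{10}w)$.
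\end{theorem}

\begin{remark}
In the schemes of Theorem~\ref{th:binary} the final word differs from the correct codeword by at most a quarter of the minimum distance. A Boolean scheme with this property, constant rate, and constant $\eps$ cannot have constant slowdown. Indeed, take the layer $f(x)=(x_i,\dots,x_i)$ and compute one output of $\hat f$, at a random position where $\Enc(0,\dots,0)$ and $\Enc(1,\dots,1)$ differ. This decodes $x_i$ from a corrupted codeword with $2^\tau$ queries, while locally decodable codes of constant rate need an unbounded number of queries~\cite{KT}.
\end{remark}

The construction is based on the idea that Panteleev and Kalachev~\cite{PK} used to obtain good quantum LDPC codes and good locally testable codes (see also~\cite{BE,DELLM}). Let $R$ be the group algebra of a finite group $G$. If the checks of one code act by multiplication from the left and the checks of another act from the right, then they commute, and one can form the \emph{lifted product} of the two codes. Its codewords are arrays of \emph{constant} size over $R$. Hence a single row or column occupies a constant fraction of the array. When $G$ has expanding Cayley graphs of bounded degree, which forces it to be non-abelian, both factors can be good expander codes.

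We use this product dynamically. Suppose that a column $X=(X_c)$ is a codeword of the first code. The encoder of the second code uses only additions and right multiplications, and these operations preserve the first code. So we can run this encoder on the whole column, correcting errors in the first code after each operation. At the end we have a codeword of the lifted product, and we keep only one of its rows. The entry $X_c$ is now protected by the second code, and the distance was linear all the time. Re-encoding along the rows of an ordinary tensor product is the classical method of degree reduction~\cite{BGW,Spi}. There, however, a row is a vanishing fraction of the array, and an adversary can erase it.

To obtain a universal set of operations we also need to multiply codewords coordinatewise. For this we use Tanner codes with Reed--Solomon local codes on the coset complexes of Kaufman and Oppenheim~\cite{KO}, as proposed by Dinur, Liu, and Zhang~\cite{DLZ}. We parametrize the three families of lines by different powers of the Frobenius map, and give an explicit systematic encoder for the resulting codes of low degree.

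\begin{remark*}
LDPC codes with a multiplication property have been studied actively~\cite{DLZ,GTZ}, and good locally testable codes of this kind appear in the recent preprint~\cite{MLTC}. We do not claim the existence of good multiplicative LDPC codes as new. We give a complete construction because we need the module structure and fast systematic encoders. Gay and Jeronimo~\cite{GJ} recently obtained PCPs of length $O(n\log n)$ by encoding the history of a computation with constant overhead. In that setting a noiseless prover writes the encoding, whereas here the faulty circuit has to produce each new codeword itself.
\end{remark*}

\section{Preliminaries}

We fix a number $\kappa\le1/32$ that is a negative power of $2$, and then a power $q$ of $2$ so large that $Q:=q^3$ satisfies
\begin{equation}\label{eq:param}
d_0:=2q^2+2q\le\kappa Q,\qquad Q\ge576\,(2/\kappa)^6.
\end{equation}
Put $\F:=\F_Q$, a field of characteristic $2$. Unless stated otherwise, the constants in $O(\cdot)$ depend only on $\kappa$ and $Q$. The coordinatewise product of two functions is denoted by $x\star y$. A matrix is \emph{$\Delta$-sparse} if each row and each column has at most $\Delta$ non-zero entries.

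\subsection{Lifted product}

For a finite group $G$ let $R=\F G$. We identify $x=\sum_g x(g)g\in R$ with a function on $G$, so that $(sx)(g)=x(s^{-1}g)$ for $s\in G$. The linear map $x\mapsto\bar x$ induced by $g\mapsto g^{-1}$ satisfies $\overline{xy}=\bar y\bar x$. The \emph{augmentation ideal} $J$ is the kernel of the homomorphism $R\to\F$ that sends each $g$ to $1$. It is spanned by the elements $s-1$, $s\in G$.

A code in $R^a$ defined by equations $\sum_c h_cX_c=0$ is a right $R$-module, and a code in $R^b$ defined by equations $\sum_c X_ch_c=0$ is a left $R$-module. The classical lifted product code of such a pair~\cite{PK} consists of the $a\times b$ arrays over $R$ whose columns lie in the first code and whose rows lie in the second. In particular, it contains the array $(X_c\beta_{c'})_{c,c'}$ for any codewords $X$ and $\beta$ of the two codes.

\subsection{The groups}

Let $\fM$ be the $\F$-algebra of $3\times3$ matrices over $\F[t]/(t^m)$, with matrix units $E_{ij}$ indexed modulo $3$. For $i\in\{1,2,3\}$ put
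\[
p_i:=q^{3-i},\qquad v_i(a):=1+a^{p_i}\,tE_{i,i+1}.
\]
This makes sense in $\fM\otimes_\F\Lambda$ for $a$ in any commutative $\F$-algebra $\Lambda$. We have $v_i(a+b)=v_i(a)v_i(b)$ and $v_i(a)^2=1$. Let $G=G_m$ be the group generated by all $v_i(a)$ with $a\in\F$, and let $n:=|G|$. These are the groups used in~\cite{DLZ}, up to the choice of the quotient ring.

An element $g=1+\sum_{k=1}^{m-1}t^kg_k$ has $9(m-1)$ \emph{coordinates}, namely the entries of the matrices $g_k$. The entries of $g_k$ have \emph{level} $k$, and we order the coordinates by increasing level. Multiplication is triangular in the following sense, over any $\Lambda$.
\begin{itemize}
\item[(T)] For fixed $Z\equiv1\pmod t$, each coordinate of $Zg$ equals the same coordinate of $g$ plus an affine function of the coordinates of $g$ of lower level.
\end{itemize}
The first $j$ coordinates of an element of $G$ form a \emph{prefix} of length $j$.

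\begin{lemma}\label{lm:group}
The following statements hold.
\begin{enumerate}
\item $G_m$ is a $2$-group, $|G_m|\ge2^{(m-1)/2}$, and $|G_{m+1}|\le Q^9|G_m|$. Hence $m=\Theta(\log n)$.
\item All prefixes of length $j-1$ have the same number $b_j\le Q$ of extensions to a prefix of length $j$.
\item $J^L=0$ for $L:=5Qm^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $G_1$ is trivial, and the kernel of the surjection $G_{m+1}\to G_m$ embeds in the additive group $\F^9$. For distinct $i,j,l$ we have $[1+aE_{ij},1+bE_{jl}]=1+abE_{il}$. Using this to pass from $k\equiv1$ to $k+1$ and from $k\equiv2$ to $k+2$ (modulo $3$), we get $1+t^kE_{i,i+k}\in G$ for all $i$ and all $k$ not divisible by $3$. This proves the first statement.

By (T), left multiplication defines an action of $G$ on the tree of prefixes. It is transitive on the prefixes of each length, which gives the second statement.

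Give each coordinate a weight equal to its level. Every function on $G$ is a polynomial with individual degrees less than $Q$, and thus of weighted degree less than $L$. By (T), the operator $s-1$ lowers the weighted degree of a polynomial and annihilates constants. Hence any product of $L$ such elements acts as zero on $R$, and so it is zero.
\end{proof}

\subsection{Expander codes}

Let $\Omega:=\F^3\times G$, and let $\be_1,\be_2,\be_3$ be the standard basis of $\F^3$. The \emph{line in direction $i$} through $(c,g)\in\Omega$ consists of the points $(c+a\be_i,v_i(a)g)$, $a\in\F$. The lines in each direction partition $\Omega$. Their projections to $\F^3$ are called \emph{base lines}.

\begin{definition}
Let $\mu=(\mu_1,\mu_2,\mu_3)$ be a triple of functions $\F^3\to\F\setminus\{0\}$. The code $\cT(\mu,d)$ consists of all $X\colon\Omega\to\F$ such that for all $i$ and $(c,g)$ the function
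\[
a\mapsto\mu_i(c+a\be_i)\,X(c+a\be_i,v_i(a)g)
\]
is given by a polynomial of degree at most $d$.
\end{definition}

We write $X=(X_c)_{c\in\F^3}$, where $X_c:=X(c,\cdot)\in R$. Right translations by $G$ permute the lines, so $\cT(\mu,d)$ is a right $R$-module. For a triple $\mu$ that will be fixed in Lemma~\ref{lm:high}, we put
\[
\cA:=\cT\bigl(\mu,(1-2\kappa)Q-1\bigr),\qquad
\cA^+:=\cT\bigl(\mu,(1-\kappa)Q\bigr),\qquad
\cL:=\cT\bigl((1,1,1),d_0\bigr).
\]
We also need the mirror image $\cB:=\{(\overline{X_c})_c\mid X\in\cA\}$, which is a left $R$-module. By~\eqref{eq:param},
\begin{equation}\label{eq:mult}
\cA\subseteq\cA^+,\qquad X\star Y\in\cA^+\quad\text{for all }X\in\cA,\ Y\in\cL.
\end{equation}

\section{Proof of the main results}

\subsection{Expansion and error reduction}

Let $\Pi_i$ be the operator on $\ell^2(\Omega)$ that averages a complex function over the lines in direction $i$. The next lemma follows the method of angles between subgroups from~\cite{DJ,EJ}.

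\begin{lemma}\label{lm:mixing}
For every $S\subseteq\Omega$ we have $\|\Pi_3\Pi_2\Pi_1\one_S\|^2\le(144/Q+|S|/n)\,|S|$.
\end{lemma}
\begin{proof}
Regard $\Omega$ as the direct product of the groups $\F^3$ and $G$, acting on itself from the left. Put $u_i(a):=(a\be_i,v_i(a))$ and $\theta:=Q^{-1/2}\le1/4$. Then $\Pi_i$ is the orthogonal projection onto the vectors fixed by all $u_i(a)$. Let $D_i:=1-\Pi_i$.

Consider a pair $i$ and $j=i+1$ (modulo $3$). We have $[u_i(a),u_j(b)]=z(a^{p_i}b^{p_j})$, where the elements $z(c):=(0,1+ct^2E_{i,i+2})$ commute with all $u_i(a)$ and $u_j(b)$. Decompose $\ell^2(\Omega)$ according to the additive characters $\psi$ of $\F$ by which these elements act. If $\psi$ is trivial, then $\Pi_i$ and $\Pi_j$ commute on the corresponding subspace. Otherwise, for $b\ne0$, the operator $u_j(b)$ sends the vectors fixed by $u_i(\F)$ to eigenvectors of a non-trivial character of $u_i(\F)$. Then $\Pi_iu_j(b)\Pi_i=0$, and so $\Pi_i\Pi_j\Pi_i=\Pi_i/Q$. On such a subspace $\|\Pi_i\Pi_j\|\le\theta$, and therefore $\|\Pi_i+\Pi_j\|\le1+\theta$. In both cases
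\[
\|\Pi_i\Pi_j-\Pi_j\Pi_i\|\le2\theta,\qquad(D_i+D_j)^2\ge(1-\theta)(D_i+D_j).
\]
For $D:=D_1+D_2+D_3$ it follows that
\[
D^2=\sum_{i<j}(D_i+D_j)^2-D\ge(1-2\theta)D\ge D/2.
\]
Let $\varphi$ be orthogonal to $\ker D$. Then so is $\varphi':=\Pi_3\Pi_2\Pi_1\varphi$. Commuting $D_i$ to the right until it meets $\Pi_i$, we find $\|D\varphi'\|\le(4\theta+2\theta+0)\|\varphi\|$. Hence $\|\varphi'\|\le12\theta\|\varphi\|$.

The space $\ker D$ is fixed by all $\Pi_i$. It consists of the functions that are constant on the orbits of the group generated by all $u_i(a)$. This group projects onto $G$, so its orbits have at least $n$ points. Therefore the projection of $\one_S$ to $\ker D$ has squared norm at most $|S|^2/n$. Adding the two orthogonal contributions proves the lemma.
\end{proof}

We call a map between words over $\F$ \emph{local} if every output symbol depends on $O(1)$ input symbols, and every input symbol affects $O(1)$ output symbols. Put $\gamma:=(\kappa/2)^6/4$. The following decoder is a version of the one in~\cite{SS,Zem}.

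\begin{lemma}\label{lm:reduce}
Each of the codes $\cA^+$ and $\cB$ has a \emph{reducer}, that is, a local map $\F^\Omega\to\F^\Omega$ that sends every word at distance $e\le\gamma n$ from a codeword to a word at distance at most $e/2$ from the same codeword. In particular, the minimum distances of these codes exceed $\gamma n$.
\end{lemma}
\begin{proof}
For $\cA^+$, replace the word on every line in direction $1$ by a nearest local codeword, and then do the same in directions $2$ and $3$. Let $S_0,\dots,S_3$ be the successive sets of errors. The local codes have distance $\kappa Q$, so a line with fewer than $\kappa Q/2$ errors is corrected completely. Hence $\one_{S_i}\le(2/\kappa)\Pi_i\one_{S_{i-1}}$ pointwise. Since averaging preserves pointwise inequalities, Lemma~\ref{lm:mixing} and~\eqref{eq:param} give
\[
|S_3|\le(2/\kappa)^6\|\Pi_3\Pi_2\Pi_1\one_{S_0}\|^2\le(2/\kappa)^6(144/Q+\gamma)|S_0|\le|S_0|/2.
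\]
The code $\cB$ is obtained from a subcode of $\cA^+$ by a permutation of the coordinates, so it also has a reducer. Finally, a reducer fixes every codeword, and it would halve the weight of a non-zero codeword of weight at most $\gamma n$. So there is no such codeword.
\end{proof}

\subsection{Proof outline}

Lemma~\ref{lm:reduce} allows us to forget about faults, provided that the computation moves in small steps and never leaves the two codes.

\begin{definition}
A \emph{block} is a variable with values in $\F^\Omega$. A \emph{step} overwrites one block by a local function of $O(1)$ blocks. A \emph{protected program} is a sequence of steps such that, on every admissible input, each block at each moment contains a codeword of $\cA^+$ or of $\cB$. Which of the two codes is used may depend on the block and the moment, but not on the input.
\end{definition}

All our programs use $O(1)$ work blocks, which are zero at the start and are reset to zero at the end. We will find a codeword $\beta\in\cB$ with $\beta_0=1$, and represent an element $x\in R$ by the block
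\[
[x]:=(x\beta_c)_{c\in\F^3}\in\cB.
\]
The rest of the proof has four parts.
\begin{enumerate}
\item The code $\cA$ has an encoder made of $O(m^2)$ sparse left multiplications (Lemma~\ref{lm:high}). Through the lifted product, it lets us switch between $\cA^+$ and $\cB$ (Lemma~\ref{lm:switch}).
\item Every $b\in R$ extends to a codeword of $\cL$ (Lemma~\ref{lm:low}). For a fixed $b$ this codeword can be built into the circuit, which gives $[x]\mapsto[x\star b]$. Together with translations, this gives all sparse linear maps (Lemma~\ref{lm:linear}).
\item The encoder of $\cL$ is a short product of sparse matrices. So it can now be applied to protected data, which gives the product of two variables (Lemma~\ref{lm:product}).
\item These operations simulate a Boolean layer in place (Proposition~\ref{prop:main}). Inserting reducers after each step proves the theorems.
\end{enumerate}

\subsection{Systematic encoders}

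A \emph{left program} is a sequence of instructions $y\leftarrow\sum_ja_jy_j$ on $O(1)$ registers, where the constants $a_j\in R$ have supports of size $O(1)$. It can be run with registers in any left $R$-module. Its \emph{mirror} has the instructions $y\leftarrow\sum_jy_j\bar a_j$ and can be run in any right $R$-module.

\begin{lemma}\label{lm:high}
There exist $\mu$ and a set $I\subseteq\F^3$, both independent of $m$, with $0\in I$ and $|I|=(1-6\kappa)Q^3$, such that every $(x_c)_{c\in I}\in R^I$ extends to a unique codeword of $\cA$. This codeword is computed by a left program of length $O(m^2)$.
\end{lemma}
\begin{proof}
Put $k:=2\kappa Q\le Q/16$. By the duality of Reed--Solomon codes, $\cA$ is defined by the $3kQ^2=6\kappa Q^3$ equations
\[
\sum_{a\in\F}a^j\mu_i(c+a\be_i)\,v_i(a)X_{c+a\be_i}=0\qquad(1\le i\le3,\ c_i=0,\ 0\le j<k).
\]
Let $H$ be the matrix of this system over $R$, and let $H^0$ be its reduction modulo $J$.

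Choose all values $\mu_i(c)$ independently and uniformly. A non-trivial linear combination of the rows of $H^0$ is specified by $\ell\ge1$ base lines and a non-zero polynomial of degree less than $k$ on each of them. There are at most $(3Q^{2+k})^\ell$ such choices. The combination has the form $\mu_1f_1+\mu_2f_2+\mu_3f_3$, where the functions $f_i$ do not depend on $\mu$, and their supports cover at least $\ell(Q-k)/3$ points. At each of these points it vanishes with probability at most $1/(Q-1)$, independently. So the rows are dependent with probability at most
\[
\sum_{\ell\ge1}\Bigl(3Q^{2+Q/16}(Q-1)^{-5Q/16}\Bigr)^\ell<1.
\]
Fix $\mu$ for which they are independent, and let $I$ be the complement of a set of columns that forms an invertible submatrix of $H^0$. Translations of $\F^3$ permute the base lines and preserve degrees, so after translating $\mu$ we may assume that $0\in I$.

Multiply $H$ by the inverse of this submatrix. The system becomes $X'=VX'+V'x$, where $x=(X_c)_{c\in I}$ and $X'=(X_c)_{c\notin I}$. The entries of $V$ and $V'$ are supported on the elements $v_i(a)$, and the entries of $V$ lie in $J$. By Lemma~\ref{lm:group} we have $V^L=0$. Hence the solution is unique, and it is reached from $X'=0$ by $L$ iterations of $X'\leftarrow VX'+V'x$.
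\end{proof}

Let $\alpha\in\cA$ be the codeword with $\alpha_0=1$ and $\alpha_c=0$ for $c\in I\setminus\{0\}$. We define $\beta_c:=\overline{\alpha_c}$.

Counting equations says nothing about the code $\cL$, which has more checks than symbols. We construct its codewords from a power series solution of a Lang equation~\cite{Lang}, by a coefficient extraction in the manner of the Cartier operator.

Let $\cO:=\F[[\xi_1,\xi_2,\xi_3]]$. Denote by $\sigma$ the ring endomorphism of $\fM\otimes_\F\cO$ that is the identity on $\fM$ and the $Q$-th power map on $\cO$. For $j\ne i$ put $\lambda_{ij}:=2q^{j-i}$ if $j>i$, and $\lambda_{ij}:=2q^{3+j-i}$ if $j<i$. Then $\sum_{j\ne i}\lambda_{ij}=d_0$ for each $i$. We say that a series has \emph{$i$-excess} at most $e$ if all its monomials $\xi_1^{\nu_1}\xi_2^{\nu_2}\xi_3^{\nu_3}$ satisfy
\[
\nu_i\le e+\sum_{j\ne i}\lambda_{ij}\nu_j.
\]
Bounds on the excess add up under multiplication. A series of finite $i$-excess is a power series in the other two variables whose coefficients are polynomials in $\xi_i$. On the ring of all power series of this kind, the substitution $\xi\mapsto\xi+a\be_i$ with $a\in\F$ is a well-defined automorphism that commutes with $\sigma$.

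\begin{lemma}\label{lm:series}
There exists $U(\xi)\in\fM\otimes_\F\cO$ with $U(0)=1$ and $U\equiv1\pmod t$ such that, for each $i$, its $i$-excess is at most $p_i$ and
\begin{equation}\label{eq:shift}
U(\xi+a\be_i)=U(\xi)\,v_i(a)\qquad(a\in\F).
\end{equation}
\end{lemma}
\begin{proof}
Put $M_j:=v_j(\xi_j^Q+\xi_j)$ and $M:=M_1M_2M_3$. The convergent product
\[
U:=M^{-1}\,\sigma(M^{-1})\,\sigma^2(M^{-1})\cdots
\]
satisfies $\sigma U=MU$, $U(0)=1$, and $U\equiv1\pmod t$. A solution of $\sigma Z=MZ$ is determined by its constant term. Indeed, $\sigma$ multiplies the order of vanishing at $\xi=0$ by $Q$, while multiplication by $M$ preserves it.

Fix $i$ and write $U=v_i(\xi_i)W$. Since $M_i=v_i(\xi_i^Q)v_i(\xi_i)$, we have $\sigma W=M'W$, where
\[
M'=v_i(\xi_i^Q)\,M\,v_i(\xi_i)=\prod_{j<i}\Bigl(v_i(\xi_i^Q)M_jv_i(\xi_i^Q)\Bigr)\prod_{j>i}\Bigl(v_i(\xi_i)M_jv_i(\xi_i)\Bigr).
\]
The factor with index $j$ is its own inverse. Each of its non-constant monomials has $\nu_j\ge p_j$. It also has $\nu_i\le2Qp_i$ if $j<i$, and $\nu_i\le2p_i$ if $j>i$. In both cases $\nu_i\le\lambda_{ij}\nu_j$. Thus $(M')^{-1}$ has $i$-excess at most $0$. This property is preserved by $\sigma$, products, and limits, so it holds for $W=(M')^{-1}\sigma((M')^{-1})\cdots$. Hence $U$ has $i$-excess at most $p_i$.

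It also follows that $W$ becomes $1$ when the two variables other than $\xi_i$ are set to zero. So both sides of~\eqref{eq:shift} have the constant term $v_i(a)$. Both solve $\sigma Z=MZ$, because $M(\xi+a\be_i)=M(\xi)$ and $\sigma$ fixes $v_i(a)$. Therefore they are equal.
\end{proof}

\begin{lemma}\label{lm:low}
Let $P>9mQ^2$ be a power of $Q$. There is an $\F$-linear map $y\mapsto Y$ from $R$ to $\cL$ with $Y_0=y$. For every $c$, the map $y\mapsto Y_c$ is a product of $O(m)$ matrices that are $QP^3$-sparse and have at most $P^3n$ rows and columns.
\end{lemma}
\begin{proof}
Consider polynomials $f$ in the coordinates whose degree in the $j$-th coordinate is less than $b_j$. They have $\prod_jb_j=n$ coefficients. Let $\Lambda$ be a commutative $\F$-algebra, and let $Z\in\fM\otimes_\F\Lambda$ satisfy $Z\equiv1\pmod t$. We compute all the values $f(Zg)$, $g\in G$, by substituting one coordinate at a time. By (T), the first $j$ coordinates of $Zg$ depend only on the prefix of $g$ of length $j$. So after $j$ substitutions we have one polynomial in the remaining variables for each such prefix, with $n$ coefficients in total. Up to the order of rows and columns, the $j$-th substitution is a block-diagonal matrix with $b_j\times b_j$ Vandermonde blocks over $\Lambda$.

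For $Z=1$ and $\Lambda=\F$ these blocks have distinct nodes and are invertible. Hence every $y\in R$ is the restriction to $G$ of a unique such polynomial $f$, and the map $y\mapsto f$ is a product of $9(m-1)$ matrices that are $Q$-sparse. The total degree of $f$ is less than $9mQ$.

Define $Y(c,g)$ as the coefficient of $(\xi_1\xi_2\xi_3)^{P-1}$ in
\[
\Psi_{c,g}(\xi):=f\bigl(U(\xi)g\bigr)\prod_{j=1}^3(c_j+\xi_j)^{P-1}.
\]
For $c=0$ this coefficient is $f(U(0)g)=y(g)$. To compute $Y_c$, apply the procedure above with $Z=U$ over the algebra $\Lambda=\cO/(\xi_1^P,\xi_2^P,\xi_3^P)$ of dimension $P^3$. Then apply one linear functional $\Lambda\to\F$ to each of the $n$ values. This gives the required factorization.

It remains to show that $Y\in\cL$. Fix $i$, $c$, and $g$. The coordinates of $U(\xi)g$ have $i$-excess at most $p_i\le Q$, so $f(U(\xi)g)$ has $i$-excess at most $9mQ^2<P$. Let $h(\xi_i)=\sum_\nu h_\nu\xi_i^\nu$ be the coefficient of $\prod_{j\ne i}\xi_j^{P-1}$ in $\Psi_{c,g}$. Then
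\begin{equation}\label{eq:deg}
\deg h<(P-1)+P+(P-1)d_0.
\end{equation}
By~\eqref{eq:shift} we have $\Psi_{c+a\be_i,\,v_i(a)g}(\xi)=\Psi_{c,g}(\xi+a\be_i)$. So $Y(c+a\be_i,v_i(a)g)$ is the coefficient of $\xi_i^{P-1}$ in $h(\xi_i+a)$. For $0\le s<P$ we have $(\xi_i+a)^{lP+s}=(\xi_i^P+a)^l(\xi_i+a)^s$, since $a^P=a$. The coefficient of $\xi_i^{P-1}$ in this polynomial is $a^l$ if $s=P-1$, and zero otherwise. Thus
\[
Y(c+a\be_i,v_i(a)g)=\sum_{l\ge0}h_{lP+P-1}\,a^l.
\]
By~\eqref{eq:deg}, a non-zero term has $lP<P(d_0+1)$, that is, $l\le d_0$.
\end{proof}

From now on, $P=O(m)$ is the least power of $Q$ that exceeds $9mQ^2$.

\subsection{Code switching}

\begin{lemma}\label{lm:switch}
Each of the following is done by a protected program with $O(m^2)$ steps:
\begin{enumerate}
\item given a block $X\in\cA^+$, compute the blocks $[X_c]$, $c\in\F^3$;
\item given blocks $[x_c]$, $c\in I$, compute the codeword $X\in\cA$ with $X_c=x_c$ for $c\in I$.
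\end{enumerate}
\end{lemma}
\begin{proof}
The program of Lemma~\ref{lm:high} sends the input $(x,0,\dots,0)$ to $(\alpha_{c'}x)_{c'}$. Hence its mirror, run in a right module, sends $(X,0,\dots,0)$ to $(X\beta_{c'})_{c'}$. Run the mirror in the right module $\cA^+$, with one block for each register. Multiplication by a group element permutes the symbols of a block, so every instruction is a step, and all blocks stay in $\cA^+$. The resulting blocks are the columns of the lifted product codeword $(X_c\beta_{c'})_{c,c'}$. Its row with index $c$ is $[X_c]\in\cB$, and copying this row to a new block is one step.

For the second statement, run the program of Lemma~\ref{lm:high} in the left module $\cB$. Since $a[x]=[ax]$ for $a\in R$, we obtain the blocks $[X_c]$ for all $c\in\F^3$. They are the rows of the array $(X_c\beta_{c'})_{c,c'}$. As $\beta_0=1$, its column with index $0$ is $X$.
\end{proof}

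\subsection{Logical operations}

Sums of blocks $[x]$, their scalar multiples, the translations $[x]\mapsto[sx]$ for $s\in G$, and the preparation of a fixed block $[b]$ take one step each. We regard $R$ as $\F^n$, and pad smaller vectors and matrices with zeros.

\begin{lemma}\label{lm:linear}
There are protected programs that, given $[x]$, compute
\begin{enumerate}
\item $[x\star b]$ in $O(m^2)$ steps, for any fixed $b\in R$;
\item $[Ax]$ in $O(\Delta m^3)$ steps, for any fixed $\Delta$-sparse matrix $A\in\F^{n\times n}$;
\item $[x\circ\phi]$ in $O(m^4)$ steps, for any fixed map $\phi\colon G\to G$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:low} there is $Y\in\cL$ with $Y_0=b$. Use Lemma~\ref{lm:switch} to compute a codeword $X\in\cA$ with $X_0=x$. The map $X\mapsto X\star Y$ is a step, and its result lies in $\cA^+$ by~\eqref{eq:mult}. Switching back, we get $[(X\star Y)_0]=[x\star b]$.

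Next we apply a permutation of the coordinates, using a Bene\v{s} network~\cite{Ben}. Recall its recursive step. Let a set be split into two halves joined by a perfect matching. Then every permutation of the set is a product of three permutations, where the middle one preserves the halves and the outer ones swap some of the matched pairs.

Since $G$ is a $2$-group, it has a chain of subgroups $G=K_0>K_1>\dots>K_{\log_2n}=1$, each of index $2$ in the previous one. Choose $s_j\in K_{j-1}\setminus K_j$. Each coset $K_{j-1}g$ splits into the two right cosets $K_jg$ and $s_jK_jg=K_js_jg$, and these are matched by $h\mapsto s_jh$. By recursion, a permutation of $G$ is a product of at most $2\log_2n$ permutations, each of which swaps some disjoint pairs $\{h,s_jh\}$ for a single $j$. Such a permutation has the form
\[
x\mapsto x\star b+(s_jx)\star b'+(s_j^{-1}x)\star b''
\]
with fixed zero--one vectors $b,b',b''$. So any permutation takes $O(m^3)$ steps. By K\H{o}nig's edge colouring theorem, a $\Delta$-sparse matrix is a sum of $\Delta$ products of a diagonal matrix and a permutation matrix. Accumulating these terms one at a time proves the second statement.

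Finally, for every $h$ in the image of $\phi$, move $x(h)$ to one position of $\phi^{-1}(h)$, and put zeros elsewhere. Then repeatedly double the number of filled positions in each set $\phi^{-1}(h)$ until it is full. This writes $x\mapsto x\circ\phi$ as a product of $O(m)$ matrices that are $2$-sparse.
\end{proof}

\begin{lemma}\label{lm:product}
Let $m$ be sufficiently large, and fix functions $\chi_g\colon\F^2\to\F$, $g\in G$. There is a protected program with $O(m^{10})$ steps that, given $[x]$ and $[y]$, computes $[z]$, where $z(g)=\chi_g(x(g),y(g))$.
\end{lemma}
\begin{proof}
Write $\chi_g(u,v)=\sum_{i,j<Q}b_{ij}(g)u^iv^j$. By Lemma~\ref{lm:linear}, it is enough to compute $[x\star y]$.

The encoder of $\cL$ uses vectors of length $P^3n$, which do not fit in $O(1)$ blocks. We therefore run it on a quotient of $G$. Let $m'<m$ be the largest index with $P^3|G_{m'}|\le n$, and let $\pi\colon G\to G':=G_{m'}$ be the reduction map. By Lemma~\ref{lm:group}, $n/|G'|\le Q^9P^3=O(m^3)$. Partition $G$ into $n/|G'|$ sets, each of which is mapped bijectively onto $G'$.

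Let $S$ be one of these sets, and define $y'\colon G'\to\F$ by $y'(\pi(g)):=y(g)$ for $g\in S$. Let $Y'$ be the encoding of $y'$ given by Lemma~\ref{lm:low} for the group $G'$, and put $Y(c,g):=Y'(c,\pi(g))$. The map $\pi$ sends lines to lines and preserves their parametrization. Hence $Y\in\cL$, and $Y_0$ agrees with $y$ on $S$.

Each map $y\mapsto Y'_c$ is a product of $O(m)$ matrices of size at most $n$ that are $O(m^3)$-sparse. So by Lemma~\ref{lm:linear} we can compute all the blocks $[Y'_c]$, and then all the blocks $[Y_c]$, in $O(m^7)$ steps. We also compute $X\in\cA$ with $X_0=x$. Since $\beta_0=1$, the component of $[Y_c]$ with index $0$ is $Y_c$ itself. Therefore $X\star Y$ is a local function of these $Q^3+1$ blocks, and it lies in $\cA^+$ by~\eqref{eq:mult}. Lemma~\ref{lm:switch} now gives $[x\star Y_0]$, and multiplication by $\one_S$ gives $[x\star y\star\one_S]$. Accumulating these blocks over all $S$ takes $O(m^{10})$ steps.
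\end{proof}

\subsection{Proof of the theorems}

A \emph{memory} is a tuple of $K$ codewords of $\cA$. Their components with indices in $I$ are the \emph{memory registers}. We write each element of $\F$ as $\log_2Q$ bits. A block then has $B:=Q^3n\log_2Q$ bits, and the registers hold $(1-6\kappa)KB$ bits. The memory \emph{encodes} $x\in\{0,1\}^w$ if these bits are $x$ followed by zeros.

\begin{proposition}\label{prop:main}
Let $K$ be fixed, let $m$ be sufficiently large, and let $w+1\le(1-6\kappa)KB$. For every Boolean layer $f$ of width $w$ there is a protected program with $O_K(m^{10})$ steps that transforms the memory encoding $x$ into the memory encoding $f(x)$. The number of work blocks and the locality of the steps do not depend on $K$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lm:switch} we can load a memory register $y$ as a block $[y]$. We can also overwrite it: load all the registers of its codeword, replace one of them, and encode again.

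A \emph{batch} is a set of at most $n$ gates, each of which reads two bits of the registers and writes one. The targets are distinct, and all reading precedes all writing. To execute a batch, index its gates by elements of $G$. Go through the memory registers one at a time. For each register, use Lemma~\ref{lm:linear} to bring to position $g$ the symbol that contains the first operand of gate $g$, whenever it lies in this register. Then use Lemma~\ref{lm:product} to copy the required bit to an accumulator at those positions. Collect the second operands in the same way, and apply the gates by Lemma~\ref{lm:product}. Finally, for each register and each of the $\log_2Q$ bit positions in a symbol, move the results to their targets and insert them, again by these two lemmas. A batch thus takes $O_K(m^{10})$ steps and $O(1)$ work blocks.

We now order the gates of $f$ so that they can be evaluated in place. Consider the multigraph whose $w$ vertices are the inputs and whose $w$ edges are the gates, with loops for gates that have fewer than two inputs. In a component with $v$ vertices and $e$ edges, first evaluate the $e-v+1$ edges outside a spanning tree. Then repeatedly evaluate the edge at a leaf and discard that leaf, and at the end discard the last vertex. The number of stored bits rises by $e-v+1$, stays constant, and drops by one. Process the components in increasing order of $e-v$. These numbers sum to zero, so all their partial sums are non-positive. Hence at most $w+1$ bits have to be kept after each gate.

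Cut this order into $O_K(1)$ batches. Each batch writes its results over those of the first $w+1$ bits that are not needed after it. It remains to permute these $w+1$ bits and to erase the spare one. A permutation is a product of two involutions, and an involution is performed in $O_K(1)$ batches of at most $n/2$ disjoint swaps.
\end{proof}

\setcounter{theorem}{0}
\begin{theorem}
For every $r\in(0,1)$ there exist $\eps>0$ and an explicit family of $\eps$-tolerant schemes with Boolean layers, one for each sufficiently large $w$, of rate at least $r$ and slowdown $O(\log^{10}w)$.
\end{theorem}
\begin{proof}
Choose $\kappa$ with $1-6\kappa>r$, and then $Q$ as in~\eqref{eq:param}. A step or a reducer is a local map on $O(n)$ bits. So it can be computed by $O(1)$ Boolean layers of fan-out $2$, using $O(n)$ scratch wires whose initial values are ignored and which are finally set to zero. Let $C$ be a constant such that the work blocks and the scratch wires fit in $CB$ bits. It does not depend on $K$. Choose an integer $K_0$ with
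\[
\frac{1-6\kappa}{1+(C+1)/K_0}\ge r.
\]
Given $w$, take the largest $m$ with $(1-6\kappa)K_0B\le w$, and then the least $K$ with $(1-6\kappa)KB>w$. By Lemma~\ref{lm:group} we have $K_0<K\le Q^9K_0$ and $m=\Theta(\log w)$. Put $N:=(K+C)B$. Since $w\ge(1-6\kappa)(K-1)B$, the rate is at least $r$. From now on, constants may depend on $K_0$.

Let $\Enc(x)$ be the memory encoding $x$, followed by zeros. Let $\Dec$ apply the reducer $1+\log_2n$ times to each codeword of the memory and then read the registers.

Suppose that each input symbol of a step affects at most $C'$ output symbols. Put $\delta:=\gamma/(C'+4)$, and fix $j$ with $2^j\ge2(C'+1)\log_2Q$. To obtain $\hat f$, replace each step of the program from Proposition~\ref{prop:main} by a \emph{round}. A round performs the step and then applies the appropriate reducer $j$ times to every block, one block after another. Wires that are not in use are copied. A round has at most $h$ layers for some constant $h$, so the slowdown is $O(m^{10})$. Since $N=O(n)$, we can choose a constant $\eps>0$ with $h2^h\eps N\le\delta n/2$.

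We claim that, between rounds, every $\eps$-faulty run differs from the fault-free run in at most $\delta n$ bits. This is true at the start. Assume it at the beginning of a round, and first execute the round without new faults. After the step at most $(C'+1)\delta n\le\gamma n$ symbols are wrong. As the program is protected, the correct contents of all blocks are codewords, and Lemma~\ref{lm:reduce} applies. So at the end of the round at most $2^{-j}(C'+1)\delta n\log_2Q\le\delta n/2$ bits are wrong. Now add the faults. There are at most $h\eps N$ of them, and each can affect at most $2^h$ output bits of the round. They add at most $\delta n/2$ errors, which proves the claim.

Thus the final word differs from $\Enc(f_T\circ\dots\circ f_1(x))$ in at most $\delta n\le\gamma n/4$ bits, and $\Dec$ removes all the errors by Lemma~\ref{lm:reduce}. The data $\mu$ and $I$ have constant size. The group, the truncated series $U$, the sparse matrices, and the routings are all computed in time polynomial in $n$. Hence the family is explicit.
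\end{proof}

\begin{theorem}
For every $\eps\in(0,1/2)$ and $r\in(0,1-2\eps)$ there exist an alphabet $\Sigma$, a constant $\Delta$, and an explicit family of $\eps$-tolerant schemes over $\Sigma$ with fan-in $\Delta$, one for each sufficiently large $w$, of rate at least $r$ and slowdown $O(\log^{10}w)$.
\end{theorem}
\begin{proof}
We apply the distance amplification of Alon, Edmonds, and Luby~\cite{AEL} to every layer. Choose $\eta>0$ with $3\eta<1-2\eps$ and $(1-\eta)(1-2\eps-3\eta)>r$. Theorem~\ref{th:binary} gives an $\eps_0$-tolerant Boolean scheme of width $N$ and rate at least $1-\eta$.

Choose a constant $\lambda>0$ with $\lambda^2\le\eps_0\eta^2/2$. There are a constant $D\ge1/\eta$ and, for every perfect square $N'$, an explicit $D$-regular bipartite multigraph with $N'$ vertices on each side and normalized second singular value at most $\lambda$. For example, take the double covers of a fixed power of the Margulis graphs~\cite[Section~8]{HLW}. Fix $b$ with $2^b\ge D$, and a Reed--Solomon code over $\F_{2^b}$ of length $D$ and dimension $k:=\lfloor(1-2\eps-2\eta)D\rfloor$. It corrects up to $(\eps+\eta)D$ errors. Let $N'$ be the least square with $N'kb\ge N$. Then $N'kb=(1+o(1))N$.

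Put $\Sigma:=\F_{2^b}^D$, and define $\Phi\colon\{0,1\}^N\to\Sigma^{N'}$ as follows. Pad the word with zeros, give $kb$ of its bits to each left vertex, and write their Reed--Solomon encoding on the edges at that vertex. The symbol of a right vertex is the list of values on its edges. Let $\Phi'\colon\Sigma^{N'}\to\{0,1\}^N$ decode each left vertex to a nearest codeword and remove the padding.

Suppose that $d(y,\Phi(z))\le\eps N'$. The fraction of edges at a random left vertex that lead to corrupted symbols has mean at most $\eps$ and variance at most $\lambda^2$. By Chebyshev's inequality, it exceeds $\eps+\eta$ with probability at most $\lambda^2/\eta^2$. Hence, for large $w$,
\begin{equation}\label{eq:ael}
d(\Phi'(y),z)\le(\lambda^2/\eta^2)N'kb\le\eps_0N.
\end{equation}

Take the encoder $\Phi\circ\Enc$ and the decoder $\Dec\circ\Phi'$, and replace every layer $F$ by $\Phi\circ F\circ\Phi'$. This is a single layer of fan-in at most $\Delta:=2kbD^2$. By~\eqref{eq:ael}, the map $\Phi'$ turns every $\eps$-faulty run of the new circuit into an $\eps_0$-faulty run of the old one. So the new scheme is $\eps$-tolerant and has the same slowdown. Its rate is
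\[
\frac{w}{N'Db}=\frac wN\cdot\frac{N}{N'kb}\cdot\frac kD\ge(1-\eta)(1-o(1))(1-2\eps-3\eta),
\]
which exceeds $r$ for large $w$.
\end{proof}

\section*{Conclusions}

We have shown that a classical computation of unlimited length can be protected from a constant fraction of adversarial faults per time step at a constant rate. Over large alphabets, the trade-off between the rate and the fraction of faults is given by the Singleton bound. The lifted product enters through one property: it contains two commuting good codes whose lengths are proportional to its own.

We did not optimize the slowdown, and its true order of growth remains open. The constant $\eps$ in Theorem~\ref{th:binary} is very small, and the fan-in in Theorem~\ref{th:singleton} is very large. Our results also say nothing about quantum circuits. The switching argument needs a group action that preserves the code, while the quantum codes of~\cite{PK} already use both the left and the right action of $G$. Good quantum LDPC codes with a further large group of symmetries would be a natural starting point.

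\appendix
\section{List of symbols}

\begin{center}
\begin{tabular}{cp{0.62\textwidth}}
$w$, $N$ & widths of the simulated and of the fault-tolerant circuit\\
$\F$ & field with $Q=q^3$ elements, of characteristic $2$\\
$G=G_m$, $n$ & group generated by the $v_i(a)$, and its order\\
$R$, $J$ & group algebra $\F G$ and its augmentation ideal\\
$\Omega$ & index set $\F^3\times G$ of a block\\
$\cA$, $I$ & code of rate $1-6\kappa$ and its information set\\
$\cL$ & code of local degree $d_0=2q^2+2q$\\
$\cA^+$ & right $R$-module that contains $\cA$ and $\cA\star\cL$\\
$\cB$ & mirror image of $\cA$, a left $R$-module\\
{$[x]$} & encoding $(x\beta_c)_c\in\cB$ of $x\in R$\\
$x\star y$ & coordinatewise product\\
\end{tabular}
\end{center}

\end{document}
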